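\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[authoryear]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}{Assumption}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Reg}{\operatorname{Reg}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\wh}{\widehat}
\newcommand{\br}[1]{\langle#1\rangle}
\setlist[enumerate]{label=(\roman*),leftmargin=*,itemsep=3pt}

\title{Maximum Likelihood Estimation for Gaussian Processes with a Mat\'ern Kernel under Adaptive Sampling:\\ Convergence Rates and Optimal Regret}
\author{Claude}
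\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In Bayesian optimization and sequential design, a Gaussian process (GP) is refitted by maximum likelihood after each observation, and the fit selects the next site. Fixed-domain theory for the maximum likelihood estimator (MLE) does not cover this procedure, because it requires sites that are independent of the field. Regret theory does not cover it either, because it takes the kernel as known or overrides the MLE. This paper analyzes the procedure for the Mat\'ern kernel with unknown variance, lengthscale, smoothness, and nugget. For an arbitrary adaptive sampling rule, we bound the errors of the joint MLE and of plug-in kriging, simultaneously for all sample sizes, in terms of the realized design. When the sites fill a cube, the bounds give the nonadaptive minimax rates up to logarithmic factors, and no adaptive rule improves those rates. We then prove that the upper confidence bound algorithm, with all four parameters refitted by maximum likelihood and a polylogarithmic confidence multiplier, has cumulative regret $\sqrt T$ up to logarithmic factors. This holds in every dimension and for every smoothness, without an initial design. The exponent $1/2$ is optimal even when the kernel is known.
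\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Gaussian processes (GPs) are used both to interpolate data and to decide where data should be collected. In the second use, typified by Bayesian optimization \citep{jones1998,garnett2023}, three steps are repeated. The kernel parameters are estimated by maximum likelihood, the fitted GP chooses a site, and the response is observed there. The kernel is very often the Mat\'ern kernel
\begin{equation}\label{eq:matern}
K(x,x')=\sigma^2\frac{2^{1-\nu}}{\Gamma(\nu)}
\left(\frac{|x-x'|}{l}\right)^{\nu}\mathsf K_\nu\left(\frac{|x-x'|}{l}\right),\qquad x,x'\in\R^d,
\end{equation}
with variance $\sigma^2$, lengthscale $l$, and smoothness $\nu$, where $\mathsf K_\nu$ is a modified Bessel function. The variance $\tau^2$ of the measurement errors, or nugget, is a fourth unknown.

For sites chosen independently of the field, the joint maximum likelihood estimator (MLE) of these parameters is now understood. \citet{qaqish2026} proved that on a bounded domain it is asymptotically normal and minimax rate optimal. In particular, the smoothness is estimated at rate $n^{-d/(4\nu_0+2d)}$, where $\nu_0$ is its true value.

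However, their analysis conditions on the sites. When the sites depend on earlier responses, the responses are no longer Gaussian given the sites. There is also feedback, since a wrong kernel may choose sites at which its error never shows. Guarantees for Bayesian optimization have therefore assumed a known kernel, or have modified the estimator.

In this paper, we treat the MLE inside this loop. Let $F$ be a Mat\'ern GP observed with Gaussian noise, and let the next site maximize the kriging mean plus $b_n$ kriging standard deviations, both computed at the current MLE. Our main result is that, when $b_n$ is a sufficiently large fixed power of a logarithm, with high probability
\[
\sum_{n=1}^T\Bigl\{\max_xF(x)-F(x_n)\Bigr\}\le\sqrt T\,(\log T)^{O(1)},
\]
for every $d\ge1$ and every unknown $\nu_0>0$. We also prove that no algorithm achieves a smaller exponent. The general bound previously available for a \emph{known} kernel has exponent $(\nu_0+d)/(2\nu_0+d)$. To our knowledge, the exponent $1/2$ had been reached for Mat\'ern kernels only with known parameters and under restrictions on $\nu_0$ and $d$.

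Beyond optimization, the proof gives a likelihood theory for every adaptive sampling rule. It provides confidence regions that are valid at all sample sizes, convergence rates governed by the realized design, and a simultaneous band for plug-in kriging. We also show that adaptive sampling cannot beat the rates of \citet{qaqish2026}.

The main difficulty is a circular dependence. Under adaptive sampling, our bound on the kriging bias caused by a parameter error $\delta$ is about $\delta\sqrt{\gamma_n}$ standard deviations, where $\gamma_n$ is the effective dimension of the design. Consistency is therefore not enough: the error must be nearly as small as $\gamma_n^{-1/2}$. Whether it is depends on the design, and the design depends on the earlier kriging biases. We resolve this by induction over the rounds.

Section~\ref{sec:back} gives background and reviews earlier work. Section~\ref{sec:main} states the results, and Section~\ref{sec:discussion} describes their limitations. The proofs are in the Appendix.

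\section{Background and related work}\label{sec:back}

\subsection{Background}

Let $F$ be a centered GP with continuous paths and kernel \eqref{eq:matern}. We observe
\[
Y_i=F(x_i)+\varepsilon_i,\qquad \varepsilon_i\stackrel{\rm iid}{\sim}N(0,\tau^2),\qquad i=1,2,\ldots,
\]
at sites in a compact set $D$. Sites may repeat. For a parameter $\theta$, write $S_\theta=[K_\theta(x_i,x_j)]_{i,j\le n}$, $\Sigma_\theta=S_\theta+\tau^2I_n$, $k_\theta(x)=[K_\theta(x,x_i)]_{i\le n}$, and $Y=(Y_1,\ldots,Y_n)^\top$. The log-likelihood, kriging mean, and kriging variance are
\begin{gather*}
\ell_n(\theta)=-\tfrac12\{\log\det\Sigma_\theta+Y^\top\Sigma_\theta^{-1}Y\},\\
m_{\theta,n}(x)=k_\theta(x)^\top\Sigma_\theta^{-1}Y,\qquad
s_{\theta,n}^2(x)=K_\theta(x,x)-k_\theta(x)^\top\Sigma_\theta^{-1}k_\theta(x).
\end{gather*}
The \emph{gap} at $x$ is $G(x)=\max_DF-F(x)$, and the \emph{cumulative regret} is $\Reg_T=\sum_{n=1}^TG(x_n)$.

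\subsection{Related work on Mat\'ern inference and Bayesian optimization}

On a bounded domain, $\sigma^2$ and $l$ cannot be estimated separately when $d\le3$ \citep{zhang2004}, but they can when $d>4$ \citep{anderes2010}. Likelihood theory with known smoothness was developed by \citet{kaufman2013} and, with a nugget, by \citet{tang2021}. With unknown smoothness, \citet{simas2026} proved local asymptotic normality on grids, \citet{qaqish2026} treated the joint MLE of all four parameters, and \citet{castruccio2026} proved efficiency for a wider class of spectral densities. These papers concern nonadaptive designs. Under adaptive designs, confidence bands must in general widen with the dimension of the model, even in linear regression \citep{lattimore2023}.

A second literature concerns regret when the objective is drawn from a known GP. \citet{srinivas2010} introduced the upper confidence bound algorithm GP-UCB. Their analysis, combined with the information bound of \citet{vakili2021}, gives the exponent $(\nu+d)/(2\nu+d)$. \citet{scarlett2018} obtained the exponent $1/2$, with a lower bound, for $d=1$ and twice differentiable paths, and \citet{wang2022} did so for Brownian motion. \citet{iwazaki2025} obtained it for GP-UCB when $\nu>2$ and $2\nu+d\le\nu^2$. For the worst function in a ball of the reproducing kernel Hilbert space, the larger exponent is unavoidable \citep{scarlett2017}, and optimal regret cannot be attained for all smoothness levels at once \citep{liu2023}.

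A third line of work allows unknown kernel parameters. \citet{bull2011} showed that expected improvement with the usual estimates can fail to converge for a fixed smooth function. \citet{wang2014}, \citet{berkenkamp2019}, and \citet{ziomek2024} obtain guarantees by forcing the lengthscale to shrink or by eliminating candidate values, with the smoothness held fixed. We know of no earlier regret bound for GP-UCB with the unmodified MLE of the Mat\'ern parameters.

Several ingredients of our proofs come from earlier work. From \citet{qaqish2026} we take the spectral coordinates, the bound on the contribution of one frequency, the averaging of sampling inequalities, and the use of three frequency bands to separate the parameters. Controlling a likelihood ratio through tests goes back to \citet{schwartz1965}. The relation between kriging variances and log-determinants is used as in \citet{srinivas2010}. Restricting it to near-optimal regions is the idea of \citet{iwazaki2025}, and \citet{grill2018} counted near-optimal points of Brownian motion.

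\section{Theory}\label{sec:main}

\subsection{Model and assumptions}

We use the coordinates $\theta=(\eta,\nu,a,t)$, where $a=l^{-2}$, $t=\tau^2$, and
$e^\eta=(4\pi)^{d/2}\sigma^2l^{-2\nu}\Gamma(\nu+d/2)/\Gamma(\nu)$. Then
\[
K_\theta(x,x')=\int f_\theta(\omega)e^{i\omega^\top(x-x')},\qquad
f_\theta(\omega)=e^\eta(a+|\omega|^2)^{-\beta},\qquad\beta=\nu+d/2.
\]
Here and below, integrals over frequency are with respect to $(2\pi)^{-d}d\omega$.

\begin{assumption}[Parameter space and domain]\label{ass:param}
The true parameter $\theta_0$ lies in a compact box $\Theta\subset\R\times(0,\infty)^3$, whose smoothness interval is $[\nu_-,\nu_+]$. The domain $D$ is a compact axis-parallel cube containing $Q=[0,1]^d$.
\end{assumption}

\begin{assumption}[Adaptive sampling]\label{ass:rule}
The field, the errors, and an auxiliary random element $U$ are independent. Each site $x_{n+1}\in D$ is a measurable function of $(U,Y_1,\ldots,Y_n)$.
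\end{assumption}

We call this sequence of functions a \emph{sampling rule}, and write $P_\theta$ for the law obtained by running the rule when the parameter is $\theta$. An MLE $\wh\theta_n$ is any measurable maximizer of $\ell_n$ over $\Theta$, or over a fixed compact subset of $\Theta$ that contains $\theta_0$. Thus a box in $(\sigma^2,l,\nu,\tau^2)$ is allowed.

Fix an error probability $\alpha\in(0,1)$ and put $L_n=\log\{8(n+1)/\alpha\}$. Unless stated otherwise, constants depend only on $d$, $D$, and $\Theta$. In particular, they do not depend on $\alpha$, $\theta_0$, or the rule.

\subsection{MLE convergence rates}

The bounds involve two features of the realized design. A \emph{cell of side $h$} is a set $h(k+[0,1)^d)$ with $k\in\mathbb Z^d$. The \emph{resolution} $R_n$ is the largest $R\in\{2,4,8,\ldots\}$ such that each cell of side $1/R$ in $Q$ contains at least $R^{2\nu_0}$ of the sites $x_1,\ldots,x_n$, counted with multiplicity. If there is no such $R$, set $R_n=1$. The \emph{effective dimension} is $\gamma_n=\tr(S_{\theta_0}\Sigma_{\theta_0}^{-1})$. Put
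\[
H_n=L_n\max\{1,\gamma_n/R_n^d\},\qquad
\wh\Theta_n=\Bigl\{\theta\in\Theta:\ell_n(\theta)\ge\max_\Theta\ell_n-A_0L_n\Bigr\}.
\]

\begin{theorem}[Estimation and prediction under adaptive sampling]\label{thm:rates}
Under Assumptions~\ref{ass:param} and~\ref{ass:rule}, there are constants $A_0,A_1,C$ such that the following statements hold with probability at least $1-\alpha$, simultaneously for all $n\ge1$.
\begin{enumerate}
\item \textbf{Confidence region.} The set $\wh\Theta_n$ contains $\theta_0$ and every MLE.
\item \textbf{Rates.} If $R_n\ge L_n^{A_1}$, then every $\theta\in\wh\Theta_n$ satisfies
\[
|\eta-\eta_0|+|\nu-\nu_0|+R_n^{-2}|a-a_0|\le H_n^{A_1}R_n^{-d/2},\qquad
|t-t_0|\le H_n^{A_1}n^{-1/2}.
\]
\item \textbf{Plug-in kriging.} If $R_n\ge L_n^{A_1}$, then for all $\theta\in\wh\Theta_n$ and $x\in D$,
\[
C^{-1}\le\frac{s_{\theta,n}(x)}{s_{\theta_0,n}(x)}\le C,\qquad
|F(x)-m_{\theta,n}(x)|\le H_n^{A_1}s_{\theta,n}(x).
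\]
\end{enumerate}
\end{theorem}

Every design has $\gamma_n\le Cn^{d/(2\nu_0+d)}$ by Lemma~\ref{lem:design}. If the realized sites have fill distance $O(n^{-1/d})$ in $Q$, then $R_n\asymp n^{1/(2\nu_0+d)}$ and $H_n=O(L_n)$. Up to logarithmic factors, part (ii) then gives the rate $n^{-d/(4\nu_0+2d)}$ for $\eta$ and $\nu$, the rate $n^{-1/2}$ for $t$, and the rate $n^{-(d-4)/(4\nu_0+2d)}$ for $a$ when $d>4$. These are the rates of \citet{qaqish2026}, now valid for every rule that produces such sites.

\subsection{Regret with estimated parameters}

Given positive numbers $b_0\le b_1\le\cdots$, \emph{GP-UCB with the MLE} is the sampling rule
\begin{equation}\label{eq:ucb}
x_{n+1}\in\operatorname*{arg\,max}_{x\in D}\bigl\{m_{\wh\theta_n,n}(x)+b_ns_{\wh\theta_n,n}(x)\bigr\},\qquad n\ge0,
\end{equation}
with ties broken measurably. Before the first observation, any parameter in $\Theta$ may be used. The next theorem is our main result.

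\begin{theorem}[Regret of GP-UCB with the MLE]\label{thm:regret}
Under Assumption~\ref{ass:param}, there are constants $A_2,C$ with the following property. If $b_n\ge L_n^{A_2}$ for all $n$, then with probability at least $1-\alpha$ the rule \eqref{eq:ucb} satisfies
\begin{equation}\label{eq:regret}
\Reg_T\le C\sqrt T\;b_TL_T^{3/2}\bigl(b_T\sqrt{L_T}\bigr)^{d/(2\nu_0)}\qquad\text{for all }T\ge1,
\end{equation}
and $(\wh\eta_n,\wh\nu_n,\wh t_n)\to(\eta_0,\nu_0,t_0)$. In particular, for $b_n=L_n^{A_2}$, the regret is at most $\sqrt T\,L_T^{C}$.
\end{theorem}

No coverage condition is assumed. The proof shows that the algorithm generates the coverage that the MLE needs.

\subsection{Optimality}

\begin{theorem}[Lower bounds over all sampling rules]\label{thm:lower}
Let Assumption~\ref{ass:param} hold. The constants $c>0$ below may depend on $\theta_0$.
\begin{enumerate}
\item \textbf{Regret.} For each $\epsilon>0$, there is $c$ such that, for all large $T$, every sampling rule has $\E_{\theta_0}\Reg_T\ge cT^{1/2-\epsilon}$. The rule may depend on $\theta_0$ and $T$.
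\item \textbf{Estimation.} Let $\theta_0$ be interior to $\Theta$, and put $R=n^{1/(2\nu_0+d)}$. Let $g$ be one of the coordinates $\nu,\eta,t$, or $a$ if $d\ge4$. Let $r_n$ be $R^{-d/2}$ for $\nu$, $R^{-d/2}\log n$ for $\eta$, and $n^{-1/2}$ for $t$. For $a$, let it be $(\log n)^{-1/2}$ if $d=4$ and $R^{2-d/2}$ if $d>4$. There are $c$ and $\theta_n\to\theta_0$ such that, for all large $n$, every sampling rule and every estimator $\wh g$ based on $n$ observations satisfy
\[
\max_{\theta\in\{\theta_0,\theta_n\}}P_\theta\{|\wh g-g(\theta)|\ge cr_n\}\ge1/4.
\]
\end{enumerate}
\end{theorem}

Take $\alpha=1/T$ in Theorem~\ref{thm:regret}. By Cauchy--Schwarz, the exceptional event adds at most $CT\sqrt\alpha=C\sqrt T$ to the expected regret. The optimal expected regret is therefore $T^{1/2+o(1)}$ for every Mat\'ern kernel in every dimension, and \eqref{eq:ucb} attains it without knowing the parameters.

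\subsection{Consistency under slow coverage}

A weaker bound holds with no reference to the effective dimension.

\begin{theorem}[Consistency]\label{thm:prelim}
Under Assumptions~\ref{ass:param} and~\ref{ass:rule}, there are $\kappa,C>0$ such that, with probability at least $1-\alpha$, for all $n\ge1$ and $\theta\in\wh\Theta_n$,
\begin{equation}\label{eq:prelim}
|\eta-\eta_0|+|\nu-\nu_0|\le CL_n^{3/2}R_n^{-\kappa}.
\end{equation}
\end{theorem}

Thus a polylogarithmic number of well-spread sites makes the amplitude and smoothness estimates consistent, whatever the rule does with the other sites.

\subsection{Known parameters}

\begin{corollary}[Known parameters]\label{cor:known}
Under Assumption~\ref{ass:param}, run \eqref{eq:ucb} with $\theta_0$ in place of $\wh\theta_n$ and with $b_n=C_1\sqrt{L_n}$, for a suitable constant $C_1$. With probability at least $1-\alpha$, we have $\Reg_T\le C\sqrt T\,L_T^{2+d/(2\nu_0)}$ for all $T\ge1$.
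\end{corollary}

\subsection{Proof heuristic}

The estimation results rest on a change of measure. If an observable event is very unlikely under $P_\theta$, then under the truth it is unlikely to occur while $\ell_n(\theta)$ is nearly as large as $\ell_n(\theta_0)$. This is true for any sampling rule. Consequently each $\theta\in\wh\Theta_n$ agrees with its own predictions: the posterior mean under $\theta$ of the energy of $F$ near frequency $R$ is close to the prior mean under $\theta$. For $R$ well below $R_n$, the posterior mean depends only weakly on the parameter. The prior means under $\theta$ and $\theta_0$ must then be close, and three values of $R$ determine $(\eta,\nu,a)$.

The regret bound uses a geometric fact. On cells of side $h$, the field contains independent components of size $h^{\nu_0}$. These break near ties, so few cells come within $h^{\nu_0}$ of the maximum. Each such cell has bounded dimension at that accuracy. An algorithm with a valid band therefore builds a design whose effective dimension is polylogarithmic.

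The two arguments fit together as follows. If the band was valid in all earlier rounds, then $\gamma_n/R_n^d$ is at most a power of $L_n$ that \emph{does not depend on the multipliers} $b_j$. Theorem~\ref{thm:rates} then makes the band valid in round $n$, once $b_n$ is a large enough power of $L_n$.

\section{Discussion and future work}\label{sec:discussion}

Refitting a Mat\'ern GP by maximum likelihood on adaptively collected data costs only logarithmic factors in estimation, when the sites fill a cube. It costs only logarithmic factors in regret as well. The results have several limitations.

First, we have not optimized the powers of $L_n$, and they grow with $d/\nu_-$. The theorems identify exponents of $n$ and $T$, and make no claim about small samples. The multiplier in Theorem~\ref{thm:regret} is larger than the customary $\sqrt{L_n}$, which we handle only for known parameters. Whether the customary choice works with the MLE remains open, as does the same question for expected improvement and Thompson sampling.

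Next, we prove no limit distribution, and the logarithmic loss leaves the lengthscale undetermined when $d=4$. For nonadaptive designs, the results of \citet{qaqish2026} are more precise in both respects.

Finally, we assume that the field is drawn from the isotropic Mat\'ern model and that the errors are Gaussian with positive variance. Separate lengthscales for the coordinates, noiseless observations, and misspecified models need further work.

\appendix
\section*{Appendix}
The lemmas are collected in Appendix~\ref{app:lemmas}. Appendix~\ref{app:main} derives the results of Section~\ref{sec:main} from them, and Appendix~\ref{app:proofs} proves them.

\section{Lemmas}\label{app:lemmas}

\subsection{Notation for the proofs}

We usually omit $n$, and write $L=L_n$ and $H=H_n$. A subscript $0$ on $f,m,s,S,\Sigma,P$ and similar objects stands for $\theta_0$. Put $\Delta\nu=\nu-\nu_0$, and likewise for the other coordinates. Let $\mathcal F_n=\sigma(U,Y_1,\ldots,Y_n)$, $\br\omega=(1+|\omega|^2)^{1/2}$, $\beta_\pm=\nu_\pm+d/2$, and $Q_-=[1/4,3/4]^d$. A number is \emph{dyadic} if it is an integer power of two. The constants $c,C$ may change between occurrences. Since $H\ge L>2$, a constant factor can be absorbed into a power of $L$ or $H$.

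Put $\zeta=\frac12\min\{1,\nu_-\}$. The spectral formula gives
\begin{equation}\label{eq:increments}
\E_\theta|F(x)-F(y)|^2\le C|x-y|^{3\zeta}.
\end{equation}
Round $j$ is the choice of $x_{j+1}$, and $\varsigma_j=s_{\theta_0,j}(x_{j+1})$ is the true kriging standard deviation at that site.

For a finite measure $\mu$ on $D$, let $\wh\mu(\omega)=\int e^{-i\omega^\top x}d\mu$. We identify a function $g$ with $g\,dx$ and a vector $\lambda$ with $\sum_i\lambda_i\delta_{x_i}$. For real $\mu$, let $m_\theta(\mu)$ and $s_\theta^2(\mu)$ be the kriging mean and variance of $\int F\,d\mu$. With $\|u\|_\theta^2=\int|\wh u|^2/f_\theta$, the standard primal and dual formulas are
\begin{equation}\label{eq:variational}
s_\theta^2(\mu)=\min_{\lambda\in\R^n}\Bigl\{\int f_\theta|\wh\mu-\wh\lambda|^2+t|\lambda|^2\Bigr\}
=\sup_{u\ne0}\frac{(\int u\,d\mu)^2}{\|u\|_\theta^2+t^{-1}\sum_iu(x_i)^2}.
\end{equation}
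The minimizer $\lambda_\theta(\mu)$ is linear in $\mu$, and $m_\theta(\mu)=\lambda_\theta(\mu)^\top Y$. Write $e_\theta(\mu)=\mu-\lambda_\theta(\mu)$. Finally, put
\[
z_\omega=(e^{i\omega^\top x_j})_{j\le n},\qquad q_\theta(\omega)=z_\omega^*\Sigma_\theta^{-1}z_\omega,\qquad w=\Sigma_0^{-1}Y.
\]
Then $S_\theta=\int f_\theta z_\omega z_\omega^*$ and $\gamma_n=\int f_0q_0$.

\subsection{Probabilistic and spectral foundations}

The first lemma is standard; see, for example, \citet{bect2019}. It applies to any GP prior with continuous paths.

\begin{lemma}[Conditioning on adaptive data]\label{lem:condition}
Under $P_\theta$, the law of $F$ given $\mathcal F_n$ is Gaussian with the kriging mean and covariance. The standardized innovations
\[
\xi_{j+1}=\{Y_{j+1}-m_{\theta,j}(x_{j+1})\}/\{s_{\theta,j}^2(x_{j+1})+t\}^{1/2}
\]
are standard normal and independent of $\mathcal F_j$, and $Y^\top\Sigma_\theta^{-1}Y=\sum_{j\le n}\xi_j^2$. The density of $P_\theta$ with respect to $P_0$ on $\mathcal F_n$ is $\exp\{\ell_n(\theta)-\ell_n(\theta_0)\}$.
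\end{lemma}

The next lemma is deterministic, so it can be applied to the realized sites.

\begin{lemma}[Design bounds]\label{lem:design}
The following statements hold for all sites in $D$ and all $\theta\in\Theta$.
\begin{enumerate}
\item Every finite complex measure $\mu$ on $D$ satisfies $f_\theta(\omega)|\wh\mu(\omega)|^2\le C\int f_\theta|\wh\mu|^2$. Moreover,
\[
f_\theta q_\theta\le C\min\{1,nf_\theta\},\qquad\gamma_n\le Cn^{d/(2\beta_0)},\qquad\gamma_n\le C\sum_{j<n}\varsigma_j^2.
\]
\item We have $c/(n+1)\le s_\theta^2(x)\le C$. If $x$ lies in a cell of side $h\le1$ containing $k$ sites, then $s_\theta^2(x)\le C\{h^{2\zeta}+(k+1)^{-1}\}$. Also $R_n\ge c\,(\sup_Ds_\theta)^{-1/\max\{\nu,\nu_0\}}$.
\item If $R_n\ge2$ and $g\in L^2$ is supported in $Q_-$, then $s_\theta^2(g)\le C(R_n^{-2\beta}+R_n^{-2\beta_0})\|g\|_{L^2}^2$.
\item If $J\subset\{0,\ldots,n-1\}$ and the sites $x_{j+1}$, $j\in J$, lie in one cell of side $h\le1$, then $\sum_{j\in J}\varsigma_j^2\le C(L+|J|h^{2\nu_0})$.
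\end{enumerate}
\end{lemma}

To measure the energy of $F$ near a frequency, fix a real $\psi\in C_c^\infty((0,1)^d)$ with $\|\psi\|_{L^2}=1$ and $|\wh\psi(\omega)|\le C|\omega|^{\beta_++3}$. A normalized high-order derivative of a bump function will do. For dyadic $R\ge4$, the cube $Q_-$ contains $N=(R/2)^d$ cells of side $1/R$, which carry the orthonormal functions $\psi_k(x)=R^{d/2}\psi(Rx-k)$. Define
\begin{gather*}
Z(R)=\frac1N\sum_k\Bigl(\int F\psi_k\,dx\Bigr)^2,\qquad V_\theta(R)=\E_\theta Z(R),\\
\bar Z_\theta(R)=\frac1N\sum_k\{m_\theta(\psi_k)^2+s_\theta^2(\psi_k)\}.
\end{gather*}
By Lemma~\ref{lem:condition}, $\bar Z_\theta(R)=\E_\theta\{Z(R)\mid\mathcal F_n\}$.

\begin{lemma}[Band energies]\label{lem:band}
\leavevmode
\begin{enumerate}
\item We have $V_\theta(R)\asymp R^{-2\beta}$. If $X$ is $Z(R)$ or $\bar Z_\theta(R)$, then for $y>0$,
\[
P_\theta\bigl\{|X/V_\theta(R)-1|>C(\sqrt{y/N}+y/N)\bigr\}\le2e^{-y}.
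\]
\item There is a constant $R_*\ge4$ such that, for dyadic $R\ge R_*$ and all $\theta\in\Theta$,
\[
|\Delta\eta|+|\Delta\nu|+R^{-2}|\Delta a|\le C(\log R)\max_{j=0,1,2}\Bigl|\log\frac{V_\theta(2^jR)}{V_0(2^jR)}\Bigr|.
\]
\end{enumerate}
\end{lemma}

\begin{lemma}[Few cells are nearly optimal]\label{lem:near}
For each $n\ge0$, the following holds with $P_0$-probability at least $1-e^{-2L}$. For every dyadic $h\le1$ with $h^{\nu_0}\ge1/(n+1)$, the set $\{x\in D:G(x)\le h^{\nu_0}/\sqrt L\}$ meets at most $CL$ cells of side $h$.
\end{lemma}

\subsection{Likelihood control}

When $R_n\ge2$, let $\widetilde F$ equal, on each cell of side $1/R_n$ in $Q$, the average of the responses in that cell. Let $\widetilde Z(R)$ be $Z(R)$ with $\widetilde F$ in place of $F$. We say that $\theta$ \emph{passes the checks} at time $n$ if
\begin{align}
|Y^\top\Sigma_\theta^{-1}Y-n|&\le C(\sqrt{nL}+L),\label{eq:check1}\\
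|\bar Z_\theta(R)/V_\theta(R)-1|&\le C\sqrt L\,R^{-d/2},\label{eq:check2}\\
|\{\widetilde Z(R)/V_\theta(R)\}^{1/2}-1|&\le C\sqrt L\,(R^{-d/2}+R^{\nu_+}R_n^{-\zeta}).\label{eq:check3}
\end{align}
The last two are required for all dyadic $R$ with $4\le R\le R_n$ and $R^d\ge L$. The constant is fixed in the proof of the next lemma. Passing the checks is an $\mathcal F_n$-measurable event.

\begin{lemma}[The good event]\label{lem:good}
For a suitable $A_0$ and every sampling rule, there is an event $\mathcal G$ with $P_0(\mathcal G)\ge1-\alpha$ on which the following statements hold for all $n\ge0$.
\begin{enumerate}
\item $\|F\|_{C^\zeta(D)}\le C\sqrt L$ and $|Y|^2\le CnL$.
\item $|F(x)-m_0(x)|\le C\sqrt L\,s_0(x)$ for all $x\in D$.
\item $\int\phi f_0|\wh w|^2\le2\int\phi f_0q_0+CL$ for $\phi=1$ and for $\phi=\br\omega^{-4}$.
\item If $n\ge1$, then $\theta_0$ belongs to $\wh\Theta_n$ and passes the checks. Each $\theta\in\wh\Theta_n$ is within distance $n^{-2}$ of some $\theta'\in\Theta$ that passes the checks and has $|\ell_n(\theta')-\ell_n(\theta_0)|\le CL$.
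\item The conclusion of Lemma~\ref{lem:near} holds.
\end{enumerate}
\end{lemma}

The next lemma compares kriging under two parameters. Put
\begin{gather*}
M=\max\{\gamma_n,R_n^d\},\qquad\delta=|\Delta\eta|+|\Delta\nu|+R_n^{-2}|\Delta a|,\\
B=\sqrt L+L\delta\sqrt M,\qquad B_+=B+|\Delta t|\sqrt M.
\end{gather*}
If $R_n\ge L$, then $L\le M\le n$ and $R_n^{2\beta_0}\le n$.

\begin{lemma}[Kriging under a nearby parameter]\label{lem:compare}
On $\mathcal G$, suppose that $R_n\ge L$ and that $\theta\in\Theta$ has $|\Delta\nu|\le\nu_-/L$. Then:
\begin{enumerate}
\item $s_\theta(x)\asymp s_0(x)$ on $D$.
\item $|m_\theta(\mu)-m_0(\mu)|\le CB_+s_\theta(\mu)$ for every finite real measure $\mu$ on $D$.
\item $n|\Delta t|\le C\{|\log\det\Sigma_\theta-\log\det\Sigma_0|+B\sqrt M\}$.
\item For dyadic $R$ with $4\le R\le R_n$,
\begin{align*}
\Bigl[\sum_k\{m_\theta(\psi_k)-m_0(\psi_k)\}^2\Bigr]^{1/2}&\le CR_n^{-\beta_0}B_+,\\
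\Bigl|\sum_k\{s_\theta^2(\psi_k)-s_0^2(\psi_k)\}\Bigr|&\le CR_n^{-2\beta_0}B_+\sqrt M.
\end{align*}
\end{enumerate}
\end{lemma}

\subsection{Nearly optimal rounds}

\begin{lemma}[Total variance of nearly optimal rounds]\label{lem:rounds}
On $\mathcal G$, for all $n\ge1$ and all $b\ge1$,
\[
\sum_{j<n}\varsigma_j^2\,\mathbf 1\{G(x_{j+1})\le b\varsigma_j\}\le CL^3(b\sqrt L)^{d/\nu_0}.
\]
\end{lemma}

\section{Proofs of the main-body theorems and corollary}\label{app:main}

All upper bounds are proved on the event $\mathcal G$. The proof of Theorem~\ref{thm:prelim} uses only the lemmas, so it may be read first.

\subsection{Proof of Theorem~\ref{thm:rates}}

Part (i) follows from Lemma~\ref{lem:good}(iv), because an MLE has $\ell_n(\wh\theta_n)\ge\ell_n(\theta_0)$. Appendix~\ref{app:prelim} proves \eqref{eq:prelim} for all members of $\wh\Theta_n$ and all parameters that pass the checks. If $A_1\ge1$ is large and $R_n\ge L^{A_1}$, all these parameters therefore satisfy
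\begin{equation}\label{eq:close}
|\Delta\eta|+|\Delta\nu|\le\nu_-/L,
\end{equation}
and Lemma~\ref{lem:compare} applies to them. In Steps 1--3, $\theta$ is one of the parameters $\theta'$ of Lemma~\ref{lem:good}(iv).

\medskip\noindent\textbf{1. The nugget.}
Apply \eqref{eq:check1} to $\theta$ and $\theta_0$. Since their log-likelihoods differ by at most $CL$, their log-determinants differ by at most $C\sqrt{nL}$. Lemma~\ref{lem:compare}(iii) and $M\le n$ give
\begin{equation}\label{eq:nugget}
|\Delta t|\le CB/\sqrt n,\qquad B_+\le CB.
\end{equation}

\noindent\textbf{2. The two posterior energies are close.}
Let $\rho\ge4$ be dyadic, put $R=R_n/\rho$, and suppose for now that $R\ge\max\{R_*,L\}$. Take $R'\in\{R,2R,4R\}$. By \eqref{eq:close} and $\log R_n\le L$,
\[
V_\theta(R')\asymp V_0(R')\asymp R^{-2\beta_0}.
\]
At scale $R'$, check \eqref{eq:check2} bounds both $\sum_km_\theta(\psi_k)^2$ and $\sum_km_0(\psi_k)^2$ by $CR^{d-2\beta_0}$. We bound the difference of these two sums by Cauchy--Schwarz. Lemma~\ref{lem:compare}(iv) then gives
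\begin{align*}
R^{2\beta_0}|\bar Z_\theta(R')-\bar Z_0(R')|
&\le CB\bigl(\rho^{-\beta_0}R^{-d/2}+\rho^{-2\beta_0}R^{-d}\sqrt M\bigr)\\
&=CBR_n^{-d/2}\bigl(\rho^{-\nu_0}+\rho^{-2\nu_0}\sqrt{M/R_n^d}\bigr)\\
&\le C\rho^{-\nu_-}H^{1/2}\bigl(\sqrt L\,R_n^{-d/2}+H\delta\bigr).
\end{align*}
The last line uses $B\le\sqrt L+H\delta R_n^{d/2}$.

\medskip\noindent\textbf{3. Absorbing the error.}
Combine Step 2 with \eqref{eq:check2} for $\theta$ and $\theta_0$. This bounds $|V_\theta(R')/V_0(R')-1|$. It also bounds the logarithm of the ratio, because the ratio is bounded above and below. By Lemma~\ref{lem:band}(ii) and $L\le H$,
\[
\delta\le CL^{3/2}\rho^{d/2}R_n^{-d/2}+C'\rho^{-\nu_-}H^{5/2}(R_n^{-d/2}+\delta),
\]
where $C'$ does not depend on $\rho$. Choose the smallest dyadic $\rho\ge4$ with $C'\rho^{-\nu_-}H^{5/2}\le1/2$. Then $\rho\le H^C$, and
\begin{equation}\label{eq:delta}
\delta\le H^CR_n^{-d/2}.
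\end{equation}
If this $\rho$ violates $R\ge\max\{R_*,L\}$, then $R_n\le H^C$. In that case \eqref{eq:delta} follows from the boundedness of $\Theta$, with a larger exponent. In both cases $B\le H^C$, and \eqref{eq:nugget} gives $|\Delta t|\le H^Cn^{-1/2}$.

\medskip\noindent\textbf{4. Conclusion.}
Moving the parameter by $n^{-2}$ preserves these bounds on $\delta$ and $\Delta t$, up to a constant factor. They therefore hold throughout $\wh\Theta_n$, which is part (ii). They also imply $B_+\le H^C$ throughout $\wh\Theta_n$. Part (iii) now follows from Lemma~\ref{lem:compare}(i)--(ii) and Lemma~\ref{lem:good}(ii). None of the exponents depends on $A_1$, so we may increase $A_1$ until it exceeds all of them. \qed

\subsection{Proof of Theorem~\ref{thm:regret}}

Write $\wh m_n$ and $\wh s_n$ for the kriging mean and standard deviation at $\wh\theta_n$. Call round $n$ \emph{valid} if $|F-\wh m_n|\le\frac12b_n\wh s_n$ on $D$. We prove by induction that every round is valid. Call round $n$ \emph{early} if $n<L_n^{A_3}$, and \emph{late} otherwise. We will choose $A_3$ first and $A_2$ last. No constant in Steps 1--5 depends on $A_2$ or on the sequence $(b_n)$.

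\medskip\noindent\textbf{1. Consequences of validity.}
In a valid round $j$, the rule \eqref{eq:ucb} gives, for every $x\in D$,
\[
F(x)+\tfrac12b_j\wh s_j(x)\le F(x_{j+1})+\tfrac32b_j\wh s_j(x_{j+1}).
\]
Taking $x$ to maximize $F$, and then $\wh s_j$, we obtain
\begin{equation}\label{eq:valid}
G(x_{j+1})\le\tfrac32b_j\wh s_j(x_{j+1}),\qquad
\sup_D\wh s_j\le3\wh s_j(x_{j+1})+4\|F\|_\infty/b_j.
\end{equation}
Multiply the second inequality by $G(x_{j+1})$. On the right side, use $G\le2\|F\|_\infty$ in the first term and the first inequality in the second term. This eliminates $b_j$:
\begin{equation}\label{eq:free}
G(x_{j+1})\sup_D\wh s_j\le12\|F\|_\infty\,\wh s_j(x_{j+1}).
\end{equation}

\noindent\textbf{2. Early rounds are valid.}
For every $\theta$, Cauchy--Schwarz gives $m_\theta(x)^2\le K_\theta(x,x)\,Y^\top\Sigma_\theta^{-1}Y\le CnL$. By Lemma~\ref{lem:design}(ii), $|F-\wh m_n|\le C(n+1)\sqrt L\,\wh s_n$. An early round is therefore valid if $A_2$ is large compared with $A_3$.

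\medskip\noindent\textbf{3. Coverage in late rounds.}
Let $n$ be late, and suppose that all earlier rounds are valid. At most $C\sqrt n$ cells of side $n^{-1/(2d)}$ meet $D$. One of them contains at least $c\sqrt n$ of the sites $x_{j+1}$ with $\lfloor n/2\rfloor\le j<n$. Let $j$ index the last of these. Lemma~\ref{lem:design}(ii) holds for every parameter, so it gives $\wh s_j(x_{j+1})\le Cn^{-c}$. Also $L_j\ge\sqrt{L_n}$, since $L_n\le L_j+\log2$ and $L_j>2$. By \eqref{eq:valid},
\[
\sup_D\wh s_j\le CL_n^{-cA_3}+CL_n^{(1-A_2)/2}.
\]
When this bound is at most one, Lemma~\ref{lem:design}(ii) gives $R_n\ge R_j\ge c(\sup_D\wh s_j)^{-1/\nu_+}$. We can thus fix $A_3$ so that, for all sufficiently large $A_2$,
\begin{equation}\label{eq:covered}
R_n\ge L_n^{A_1}.
\end{equation}
The same argument applies to every earlier late round. Hence Theorem~\ref{thm:rates}(iii) gives $\wh s_j\asymp s_{\theta_0,j}$ in all late rounds $j\le n$.

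\medskip\noindent\textbf{4. The effective dimension.}
Put $\bar s=\sup_Ds_{\theta_0,n}$. True kriging variances decrease with time, so $\sup_D\wh s_j\ge c\bar s$ in each late round $j<n$. For these rounds, \eqref{eq:free} gives $G(x_{j+1})\le b\varsigma_j$ with $b=C\sqrt L/\bar s$. Since $\bar s$ is bounded, we may take $b\ge1$. There are at most $L^{A_3}+1$ early rounds before $n$. Lemma~\ref{lem:design}(i), Lemma~\ref{lem:rounds}, and the bound $R_n\ge c\bar s^{-1/\nu_0}$ now give
\[
\gamma_n\le C\sum_{j<n}\varsigma_j^2\le CL^{A_3}+CL^3(L/\bar s)^{d/\nu_0}
\le CL^{A_3}+CL^{3+d/\nu_-}R_n^d.
\]
Thus $H_n\le L_n^{A_4}$ for a constant $A_4$ that does not depend on $A_2$.

\medskip\noindent\textbf{5. Closing the induction.}
By \eqref{eq:covered} and Theorem~\ref{thm:rates}(iii), $|F-\wh m_n|\le L_n^{A_1A_4}\wh s_n$. Round $n$ is therefore valid if $A_2\ge A_1A_4+1$. Hence all rounds are valid.

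\medskip\noindent\textbf{6. Summing the gaps.}
The early rounds before $T$ contribute at most $CL_T^{A_3+1/2}\le Cb_T$ to the regret. A late round $j<T$ has $G(x_{j+1})\le Cb_T\varsigma_j$, by \eqref{eq:valid} and Step 3. Cauchy--Schwarz and Lemma~\ref{lem:rounds} give
\[
\sum_{j<T,\ j\text{ late}}G(x_{j+1})
\le Cb_T\Bigl(T\sum_{j<T,\ j\text{ late}}\varsigma_j^2\Bigr)^{1/2}
\le C\sqrt T\,b_TL_T^{3/2}(b_T\sqrt{L_T})^{d/(2\nu_0)}.
\]
This proves \eqref{eq:regret}. All sufficiently large $n$ are late. Consistency therefore follows from \eqref{eq:close} and from $|\wh t_n-t_0|\le L_n^{A_1A_4}n^{-1/2}$. \qed

\subsection{Proof of Theorem~\ref{thm:lower}}

For part (i), we compare a path with its translates, as \citet{scarlett2018} did in one dimension.

\medskip\noindent\textbf{1. A set of regular paths.}
Let $D^+=D+[-1,1]^d$ and $G^+=\max_{D^+}F-F$. Choose $0<p<\min\{\nu_0,2\}<p'$ with $p\ne1$ and $p'/(2p)\le1/2+\epsilon$. Almost surely $F\in C^p(D^+)$, by Kolmogorov's criterion applied to $F$ or its gradient. We claim that almost surely
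\begin{equation}\label{eq:volume}
\vol\{x\in D^+:G^+(x)\le y\}=O(y^{d/p'})\qquad(y\downarrow0).
\end{equation}
If $\nu_0\le2$, apply Lemma~\ref{lem:near} on $D^+$ with $\alpha=1/2$ and $n=\lceil h^{-\nu_0}\rceil$. The claim follows from the Borel--Cantelli lemma.

Suppose that $\nu_0>2$. The coordinate functions on $D^+$ have extensions of finite $\|\cdot\|_0$ norm. Hence, on $D^+$, $F$ has the law of $F'(x)+\xi^\top x$, where $F'$ is a continuous GP and $\xi\sim N(0,c^2I_d)$ is independent of it. The function $W(v)=\max_{D^+}\{F'(x)+v^\top x\}$ is convex and Lipschitz. By Alexandrov's theorem, it has a second-order expansion at almost every point, and so almost surely at $\xi$. There are then random $x^*$ and $C_F$ such that $W(\xi+v)\le W(\xi)+v^\top x^*+C_F|v|^2$ for all $v$. Since $F(x)+v^\top x\le W(\xi+v)$, optimizing over $v$ gives $G^+(x)\ge|x-x^*|^2/(4C_F)$. This proves \eqref{eq:volume}.

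Let $u$ be a smooth bump of height one supported in the interior of $D$. By the support theorem for Gaussian measures, $\sup_{D^+}|F-u|<1/3$ with positive probability. Consequently there is a set $\mathcal A$ of paths, of positive probability, with three properties. The maximum over $D^+$ is attained in the support of $u$, the $C^p$ norm is at most a fixed constant, and \eqref{eq:volume} holds for all $y\le1$ with a fixed constant.

\medskip\noindent\textbf{2. Translates are hard to distinguish.}
Fix $F\in\mathcal A$ and a small $h>0$. For $|v|\le h$, put $F_v=F(\cdot-v)$. Its gap function on $D$ is $G^+(\cdot-v)$. For $x\in D$,
\begin{equation}\label{eq:shift}
|F_v(x)-F(x)|^2\le C\{h^pG^+(x)+h^{2p}\}.
\end{equation}
This is immediate if $p<1$. If $1<p<2$, nonnegativity of $G^+$ gives $r|\nabla F(x)|\le G^+(x)+Cr^p$ for $0<r\le1$. Hence $|\nabla F|\le C(G^+)^{1-1/p}$ on $D$. Taylor's formula and the inequality $h^2y^{2-2/p}\le h^py+h^{2p}$ prove \eqref{eq:shift}.

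Let $\mathcal R(F)$ be the expected regret of the rule for the fixed objective $F$. By the chain rule and \eqref{eq:shift}, the Kullback--Leibler divergence from the data law under $F$ to that under $F_v$ is at most $C\{h^p\mathcal R(F)+Th^{2p}\}$. Suppose that $\mathcal R(F)\le\sqrt T$, and take $h^p=c_1T^{-1/2}$ with $c_1$ small. By Pinsker's inequality, the two laws are within $1/4$ in total variation.

Draw $v$ uniformly from the ball of radius $h$, and put $y=c_2h^{p'}$ with $c_2$ small. When the data come from $F$, the site $x_i$ is independent of $v$. By \eqref{eq:volume}, the event $\{G^+(x_i-v)\le y\}$ then has probability at most $1/4$. When the data come from $F_v$, its probability is therefore at most $1/2$. We conclude that, for every $F\in\mathcal A$,
\[
\mathcal R(F)+\E_v\mathcal R(F_v)\ge\min\{\sqrt T,yT/2\}\ge cT^{1/2-\epsilon}.
\]
By stationarity, the left side has expectation $2\E_0\Reg_T$. This proves part (i).

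\medskip\noindent\textbf{3. A divergence bound for every rule.}
Let $\Sigma_0=JJ^\top$ be the Cholesky factorization. Then $\wh w(\omega)=(J^{-1}z_\omega)^*J^{-1}Y$. The entries of $J^{-1}Y$ are the innovations, and the $i$th entry of $J^{-1}z_\omega$ is bounded and $\mathcal F_{i-1}$-measurable. Therefore
\begin{equation}\label{eq:isometry}
\E_0|\wh w(\omega)|^2=\E_0q_0(\omega).
\end{equation}
Let $\theta$ have $t=t_0$, and put $X=S_\theta-S_0$. Concavity of $\log\det$ and the resolvent identity give
\[
2\{\ell_n(\theta_0)-\ell_n(\theta)\}\le\tr(\Sigma_0^{-1}X)-w^\top Xw+w^\top X\Sigma_\theta^{-1}Xw.
\]
The first two terms sum to $\int(f_\theta-f_0)(q_0-|\wh w|^2)$, which has mean zero by \eqref{eq:isometry}. The third equals $\sup_v(2v^\top Xw-v^\top\Sigma_\theta v)$. Maximizing separately at each frequency bounds it by $\int(f_\theta-f_0)^2|\wh w|^2/f_\theta$. By \eqref{eq:isometry} and Lemma~\ref{lem:design}(i), the divergence on $\mathcal F_n$ satisfies
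\begin{equation}\label{eq:KL}
\KL(P_0,P_\theta)\le C\int\frac{(f_\theta-f_0)^2}{f_\theta f_0}\min\{1,nf_0\}.
\end{equation}

\noindent\textbf{4. The alternatives.}
For $\nu$ and $\eta$, take $\Delta\nu=v$ and $\Delta\eta=2v\log R$. With $y=(a_0+|\omega|^2)/R^2$, the fraction in \eqref{eq:KL} is at most $v^2(\log y)^2\max\{y,1/y\}^{|v|}$. Also $nf_0\le C|\omega/R|^{-2\beta_0}$. Rescaling $\omega$ by $R$ bounds the divergence by $Cv^2R^d$ for small $v$.

For $a$, the fraction is at most $C(\Delta a)^2\br\omega^{-4}$, so the divergence is at most $C(\Delta a/r_n)^2$. For $t$, the data are a function of $(F,U,\varepsilon_1,\ldots,\varepsilon_n)$, so the divergence is at most $Cn(\Delta t)^2$. In each case, a small fixed multiple of $r_n$ gives divergence at most $1/2$, and hence total variation distance at most $1/2$. Le Cam's two-point inequality proves part (ii). \qed

\subsection{Proof of Theorem~\ref{thm:prelim}}\label{app:prelim}

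Put $\kappa=\min\{\zeta/2,d\zeta/(4\nu_+)\}$. By Lemma~\ref{lem:good}(iv), it suffices to prove \eqref{eq:prelim} for parameters $\theta$ that pass the checks. Since $\Theta$ is bounded, we may assume that $\sqrt L\,R_n^{-\kappa}$ is below a small constant.

Let $R$ be the largest dyadic number with $4R\le R_n^{\zeta/(2\nu_+)}$. Then $R\ge R_*$ and $R^d\ge L$. At the scales $R$, $2R$, and $4R$, the right side of \eqref{eq:check3} is at most $C\sqrt L\,R_n^{-\kappa}\le1/2$. The statistic $\widetilde Z$ is the same in the checks for $\theta$ and for $\theta_0$. Hence $|\log(V_\theta/V_0)|\le C\sqrt L\,R_n^{-\kappa}$ at these scales. Lemma~\ref{lem:band}(ii) and $\log R\le L$ complete the proof. \qed

\subsection{Proof of Corollary~\ref{cor:known}}

If $C_1$ is large, Lemma~\ref{lem:good}(ii) makes every round valid. Then $G(x_{j+1})\le\frac32b_T\varsigma_j$ for all $j<T$, by \eqref{eq:valid}. Cauchy--Schwarz and Lemma~\ref{lem:rounds} give \eqref{eq:regret}, and we substitute $b_T=C_1\sqrt{L_T}$. \qed

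\section{Proofs of the lemmas}\label{app:proofs}

\subsection{Proof of Lemma~\ref{lem:condition}}

Given $\mathcal F_j$, the site $x_{j+1}$ is fixed and $\varepsilon_{j+1}$ is independent of $F$. If the conditional law of $F$ has the stated form at time $j$, Gaussian conditioning gives the law of $\xi_{j+1}$ and the stated form at time $j+1$. By the Cholesky factorization of $\Sigma_\theta$, the squared innovations sum to $Y^\top\Sigma_\theta^{-1}Y$. For the same reason, the successive conditional densities multiply to $(2\pi)^{-n/2}e^{\ell_n(\theta)}$. \qed

\subsection{Proof of Lemma~\ref{lem:design}}

\noindent\textbf{Part (i).}
Let $\chi\in C_c^\infty(\R^d)$ equal one on $D$. Then $\wh\mu(\omega)=\int\wh\chi(\omega-\cdot)\,\wh\mu$. Apply Cauchy--Schwarz with weight $f_\theta$. The first claim follows because $f_\theta(\omega)/f_\theta(\omega')\le C\br{\omega-\omega'}^{2\beta_+}$ and $\wh\chi$ decays rapidly.

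For $\mu=\Sigma_\theta^{-1}z_\omega$, we have $\wh\mu(\omega)=q_\theta(\omega)$ and $\int f_\theta|\wh\mu|^2\le q_\theta(\omega)$. Hence $f_\theta q_\theta\le C$. Also $q_\theta\le n/t$. Integrating the resulting bound gives $\gamma_n\le Cn^{d/(2\beta_0)}$. Finally, $y/(1+y)\le\log(1+y)$ implies
\begin{equation}\label{eq:logdet}
\gamma_n\le\log\det(I+S_0/t_0)=\sum_{j<n}\log(1+\varsigma_j^2/t_0)\le C\sum_{j<n}\varsigma_j^2.
\end{equation}

\noindent\textbf{Part (ii).}
For the upper bounds, use the zero predictor or the average over the cell in \eqref{eq:variational}, together with \eqref{eq:increments}. For the lower bounds, a smooth bump $u$ of height one and width $h\le1$ has $\|u\|_\theta^2\le Ch^{-2\nu}$. With $h=1$, the dual formula gives $s_\theta^2(x)\ge c/(n+1)$.

Now put the bump in a cell of side $1/R$ in $Q$ that contains $k$ sites. This gives $(\sup_Ds_\theta)^{-2}\le C'(R^{2\nu}+k)$. Thus $k\ge R^{2\nu_0}$ whenever $2C'R^{2\max\{\nu,\nu_0\}}\le(\sup_Ds_\theta)^{-2}$. Take the largest dyadic $R\ge2$ with this property. If there is none, the claim follows from $R_n\ge1$.

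\medskip\noindent\textbf{Part (iii).}
For unit cells $E$, we use the Sobolev bound $\sum_E\sup_E|v|^2\le C\int\br\omega^{2\beta_-}|\wh v|^2$. To verify it, suppose first that $\wh v$ is supported in one unit cube. Modulation to the origin and the Sobolev embedding on each cell bound the left side by $C\|v\|_{L^2}^2$. For general $v$, sum over the unit cubes in frequency and apply Cauchy--Schwarz, using $\beta_->d/2$.

Apply this bound to the part of $v$ with $|\omega|>1$ and to the gradient of the remainder. For every $\epsilon>0$, uniformly in $\beta\in[\beta_-,\beta_+]$,
\[
\sum_E\osc_E(v)^2\le C\int\min\{1,|\omega|^2\}\br\omega^{2\beta_-}|\wh v|^2
\le\epsilon\|v\|_{L^2}^2+C_\epsilon\int|\omega|^{2\beta}|\wh v|^2.
\]
Now let $R=R_n$ and $v=\chi u$, where $\chi\in C_c^\infty((0,1)^d)$, $0\le\chi\le1$, and $\chi=1$ on $Q_-$. Then $\|v\|_\theta\le C\|u\|_\theta$. Choose one site $y_E$ in each cell $E\subset Q$ of side $1/R$. Rescaling the last display, with $\epsilon=1/4$, gives
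\begin{align*}
\|v\|_{L^2}^2&\le2R^{-d}\sum_E\{u(y_E)^2+\osc_E(v)^2\}\\
&\le2R^{-d}\sum_Eu(y_E)^2+\tfrac12\|v\|_{L^2}^2+CR^{-2\beta}\|u\|_\theta^2.
\end{align*}
We can make $\lceil R^{2\nu_0}\rceil$ such choices with disjoint sets of observations. Averaging over them gives
\[
\|u\|_{L^2(Q_-)}^2\le CR^{-2\beta}\|u\|_\theta^2+CR^{-2\beta_0}\sum_iu(x_i)^2.
\]
The claim follows from the dual formula in \eqref{eq:variational}.

\medskip\noindent\textbf{Part (iv).}
Let $y$ be a corner of the cell, and let $S_J$ be the true kernel matrix of the selected sites. It is the Gram matrix in $L^2(f_0)$ of the functions $\omega\mapsto e^{i\omega^\top(x_{j+1}-y)}$. Approximate each function by its Taylor polynomial in $\omega$ of degree $p=\lceil\nu_+\rceil$ on $|\omega|\le1/h$, and by zero elsewhere. The approximants lie in a space of bounded dimension. Each squared error is at most
\[
C\int\min\{1,(h|\omega|)^{2p+2}\}f_0\le Ch^{2\nu_0}.
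\]
Thus $S_J\preceq S'+S''$ for positive semidefinite matrices with $\operatorname{rank}S'\le C$, $\tr S'\le C|J|$, and $\tr S''\le C|J|h^{2\nu_0}$. It follows that
\[
\log\det(I+S_J/t_0)\le C(L+|J|h^{2\nu_0}).
\]
Discarding the other sites increases each kriging variance. By the identity in \eqref{eq:logdet}, the left side is therefore at least $\sum_{j\in J}\log(1+\varsigma_j^2/t_0)\ge c\sum_{j\in J}\varsigma_j^2$. \qed

\subsection{Proof of Lemma~\ref{lem:band}}

A change of variables gives
\[
\log V_\theta(R)=\eta-2\beta\log R+\Psi(\beta,a/R^2),\qquad
\Psi(\beta,y)=\log\int(y+|\omega|^2)^{-\beta}|\wh\psi(\omega)|^2.
\]
Because $\wh\psi$ vanishes to high order at zero, $\Psi$ is twice continuously differentiable for $\beta\in[\beta_-,\beta_+]$ and $y\ge0$. Moreover, $\partial_y\Psi(\beta,0)\le-c$. In particular, $V_\theta(R)\asymp R^{-2\beta}$.

The $2\pi$-periodization of $|\omega|^{-2\beta}|\wh\psi(\omega)|^2$ is bounded. For every coefficient vector $v$, we therefore have
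\[
\operatorname{Var}_\theta\Bigl(\sum_kv_k\int F\psi_k\,dx\Bigr)
=\int f_\theta(R\omega)|\wh\psi(\omega)|^2\Bigl|\sum_kv_ke^{-ik^\top\omega}\Bigr|^2\le CR^{-2\beta}|v|^2.
\]
So $Z/V_\theta$ is a weighted average of independent $\chi_1^2$ variables, with weights at most $C/N$. Hence $\log\E_\theta e^{u(Z/V_\theta-1)}\le Cu^2/N$ for $|u|\le cN$. By conditional Jensen, the same bound holds for $\bar Z_\theta$. Chernoff's inequality proves part (i).

For part (ii), Taylor expansion of $\Psi$ in its second argument gives
\[
\log\frac{V_\theta(2^jR)}{V_0(2^jR)}=v_1+jv_2+4^{-j}v_3+O\{R^{-2}(|v_2|+|v_3|)\},
\]
where
\begin{gather*}
v_1=\Delta\eta-2\Delta\nu\log R+\Psi(\beta,0)-\Psi(\beta_0,0),\\
v_2=-2\Delta\nu\log2,\qquad v_3=\partial_y\Psi(\beta,0)R^{-2}\Delta a.
\end{gather*}
The matrix with rows $(1,j,4^{-j})$, $j=0,1,2$, has determinant $9/16$. For large $R$, the remainder can be absorbed, so $|v|$ is at most a constant times the largest absolute log ratio. Finally, $|\Delta\nu|+R^{-2}|\Delta a|\le C|v|$ and $|\Delta\eta|\le C|v|\log R$. \qed

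\subsection{Proof of Lemma~\ref{lem:near}}

\noindent\textbf{Independent components.}
Fix $h$. Divide the cells $E_k=h(k+[0,1)^d)$ that meet $D$ into $3^d$ classes according to $k$ modulo $3$, and fix one class. It has at most $e^{CL}$ members. Let $\phi\in C_c^\infty((-1,2)^d)$ equal one on $[0,1]^d$, and put $\phi_k(x)=\phi(x/h-k)$. Within the class, $\phi_k$ equals one on $E_k$ and zero on the other cells.

The periodization of $\br\omega^{2\beta_+}|\wh\phi(\omega)|^2$ is bounded. A change of variables therefore gives $\|\sum_kv_k\phi_k\|_0^2\le Ch^{-2\nu_0}|v|^2$. By duality, every finite real measure $\mu$ satisfies
\[
\sum_k\Bigl(\int\phi_k\,d\mu\Bigr)^2\le Ch^{-2\nu_0}\int f_0|\wh\mu|^2.
\]
Thus $K_0(x,x')-c_0^2h^{2\nu_0}\sum_k\phi_k(x)\phi_k(x')$ is positive semidefinite for a constant $c_0>0$. We may therefore realize the field as
\[
F=F'+c_0h^{\nu_0}\sum_k\xi_k\phi_k,
\]
where $F'$ is a continuous GP and the $\xi_k$ are iid standard normal variables independent of it. Condition on $F'$. Then
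\[
X_k:=(c_0h^{\nu_0})^{-1}\sup_{E_k\cap D}F=u_k+\xi_k
\]
for fixed numbers $u_k$. A cell that meets $\{G\le h^{\nu_0}/\sqrt L\}$ has $X_k\ge\max_lX_l-r$, where $r=1/(c_0\sqrt L)$.

\medskip\noindent\textbf{Counting near ties.}
Let $\bar\Phi$ be the standard normal survival function, and put $p(y)=\sum_k\bar\Phi(y-u_k)$. Fix a large constant $A$. If the class has at most $AL$ cells, there is nothing to prove. Otherwise, choose $y$ with $p(y)=AL$. By independence, $\max_lX_l\le y$ has probability at most $e^{-AL}$.

The normal hazard rate at $x$ is at most $1+\max\{x,0\}$. For $x\le C'\sqrt L$, this gives $\bar\Phi(x-r)\le C\bar\Phi(x)$. If $C'$ is large, the terms with $y-u_k>C'\sqrt L$ contribute at most one to $p(y-r)$. Hence $p(y-r)\le CL$.

The count $\#\{k:X_k\ge y-r\}$ is a sum of independent indicators with mean $p(y-r)$. By Chernoff's inequality, it exceeds $(e-1)p(y-r)+AL$ with probability at most $e^{-AL}$. So at most $CL$ cells of the class are nearly optimal, except with probability $2e^{-AL}$. There are at most $CL$ choices of $h$ and of the class. A union bound completes the proof when $A$ is large. \qed

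\subsection{Proof of Lemma~\ref{lem:good}}

We use at most ten families of events. Within each family, the event at time $n$ fails with probability at most $e^{-2L_n}$. Since $\sum_{n\ge0}e^{-2L_n}<\alpha/38$, the total failure probability is below $\alpha$.

\medskip\noindent\textbf{Parts (i), (ii), and (v).}
By \eqref{eq:increments}, Kolmogorov's criterion, and Gaussian concentration,
\begin{equation}\label{eq:holder}
\sup_{\theta\in\Theta}P_\theta\{\|F\|_{C^\zeta(D)}>C\sqrt y\}\le e^{-y},\qquad y\ge1.
\end{equation}
Together with the normal tails of the errors, this gives part (i).

Given $\mathcal F_n$, the ratio $\{F(x)-m_0(x)\}/s_0(x)$ is standard normal. A union bound gives part (ii) on a grid in $D$ of spacing $(n+1)^{-1/\zeta}$. On the event in part (i), the $\zeta$-H\"older constants of $F$, $m_0$, and $s_0$ are at most $C\sqrt L$, $C(Y^\top\Sigma_0^{-1}Y)^{1/2}\le C\sqrt{nL}$, and $C$, respectively. Since $s_0\ge c/\sqrt{n+1}$, the bound extends to $D$. Part (v) is Lemma~\ref{lem:near}.

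\medskip\noindent\textbf{Part (iii).}
Run the same rule under the model with spectral density $f_0(1+\phi)$ and nugget $t_0$. Put
\[
X=\Sigma_0^{-1/2}\Bigl(\int\phi f_0z_\omega z_\omega^*\Bigr)\Sigma_0^{-1/2},\qquad\text{so that}\quad0\preceq X\preceq I.
\]
We have $I-(I+X)^{-1}\succeq X/2$ and $\log\det(I+X)\le\tr X$. The log-likelihood ratio of this model to the truth is therefore at least
\[
\tfrac14\int\phi f_0|\wh w|^2-\tfrac12\int\phi f_0q_0.
\]
The likelihood ratio has $P_0$-mean one by Lemma~\ref{lem:condition}. By Markov's inequality, this expression exceeds $2L$ with probability at most $e^{-2L}$.

\medskip\noindent\textbf{Part (iv): each parameter passes under its own law.}
We claim that, for any fixed $A$, the constant in the checks can be chosen so that
\begin{equation}\label{eq:own}
P_\theta\{\theta\text{ fails the checks at time }n\}\le e^{-AL}\qquad\text{for all }\theta\in\Theta.
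\end{equation}
For \eqref{eq:check1}, use the $\chi_n^2$ law from Lemma~\ref{lem:condition}. For \eqref{eq:check2}, use Lemma~\ref{lem:band}(i) and a union bound over dyadic $R\le n$.

For \eqref{eq:check3}, fix a cell $E$. Let $n_E$ be its number of sites, and put $X_E=\sum_{i\le n}\mathbf 1\{x_i\in E\}\varepsilon_i$. Each $\varepsilon_i$ is independent of $F$, $U$, and the earlier errors, which determine $x_i$. Hence $\exp(uX_E-u^2tn_E/2)$ has mean one, and
\[
P_\theta\{n_E=k,\ |X_E|>\sqrt{2tky}\}\le2e^{-y}.
\]
Take a union bound over $k\le n$ and over the at most $2n$ cells in $Q$ of dyadic side at least $n^{-1/d}$. With \eqref{eq:holder}, this gives
\[
\sup_{Q_-}|\widetilde F-F|\le C\sqrt L\,(R_n^{-\zeta}+R_n^{-\nu_0})\le C\sqrt L\,R_n^{-\zeta}
\]
outside an event of the required probability. Since $\|\psi_k\|_{L^1}\le R^{-d/2}$, we obtain $|\widetilde Z^{1/2}-Z^{1/2}|\le C\sqrt L\,R^{-d/2}R_n^{-\zeta}$. Divide by $V_\theta^{1/2}\ge cR^{-\beta}$ and apply Lemma~\ref{lem:band}(i) to $Z$. This proves \eqref{eq:own}.

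\medskip\noindent\textbf{Part (iv): transfer to the true law.}
The entries of $\Sigma_\theta$ have bounded first derivatives, and $\Sigma_\theta\succeq cI$. On the event in part (i), it follows that $|\nabla\ell_n|\le C(n^2+n|Y|^2)\le Cn^2L$ on $\Theta$. Take a deterministic net in $\Theta$ that contains $\theta_0$ and has mesh $c/(n^2L)$, with $c\le1$ small. Rounding to the net changes $\ell_n$ by at most one, and the net has at most $e^{C'L}$ points.

By Markov's inequality, all net points have $\ell_n(\theta')\le\ell_n(\theta_0)+(C'+2)L$, except with probability $e^{-2L}$. With $A_0=C'+3$, this gives $\theta_0\in\wh\Theta_n$. The net point nearest to a member of $\wh\Theta_n$ has $\ell_n(\theta')\ge\ell_n(\theta_0)-(A_0+1)L$. By Lemma~\ref{lem:condition} and \eqref{eq:own}, each net point satisfies
\[
P_0\bigl\{\ell_n(\theta')\ge\ell_n(\theta_0)-(A_0+1)L,\ \theta'\text{ fails the checks}\bigr\}\le e^{(A_0+1)L}e^{-AL}.
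\]
Take $A=2A_0$ and sum over the net. The total is at most $e^{-2L}$. The point $\theta'=\theta_0$ is included, so part (iv) follows. \qed

\subsection{Proof of Lemma~\ref{lem:compare}}

\noindent\textbf{Spectral comparison.}
Put $\Omega=n^{3/\nu_-}$. On $|\omega|\le\Omega$,
\[
|\log(f_\theta/f_0)|\le|\Delta\eta|+CL|\Delta\nu|+C|\Delta a|\br\omega^{-2}\le C.
\]
Since $|\Delta\nu|\le\nu_-/2$, we also have $\int_{|\omega|>\Omega}(f_\theta+f_0+f_0^2/f_\theta)\le Cn^{-3}$. These bounds imply $c\Sigma_0\preceq\Sigma_\theta\preceq C\Sigma_0$.

If $\mu$ has total variation at most one, then \eqref{eq:variational} gives $|\lambda_\vartheta(\mu)|\le C$ for each $\vartheta\in\Theta$. Hence $|\wh{e_\vartheta(\mu)}|^2\le Cn$. Inserting the true kriging weights in the primal formula for $\theta$ gives
\[
s_\theta^2(x)\le Cs_0^2(x)+Cn^{-2}\le Cs_0^2(x).
\]
The reverse inequality is symmetric, which proves part (i).

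Call a function $q\ge0$ \emph{admissible} if
\[
q\le Cn^3,\qquad\int_{|\omega|\le\Omega}f_0q\le CM,\qquad
\int_{|\omega|\le\Omega}\br\omega^{-4}f_0q\le C(L+MR_n^{-4}).
\]
If $f_0q\le C$ on $|\omega|\le\Omega$, the third condition follows from the second. To see this, split the integral at $|\omega|=R_n$ and use $\int_{|\omega|\le R_n}\br\omega^{-4}\le C(L+R_n^{d-4})$. For admissible $q$, the spectral comparison and $|\Delta a|\le C$ give
\begin{equation}\label{eq:admissible}
\int f_\theta q\le CM,\qquad\int\frac{(f_\theta-f_0)^2}{f_\theta}q\le CB^2,\qquad\int|f_\theta-f_0|q\le CB\sqrt M.
\end{equation}
The third bound follows from the first two by Cauchy--Schwarz. The function $q_0$ is admissible by Lemma~\ref{lem:design}(i), and so is $q_\theta\le Cq_0$. By Lemma~\ref{lem:good}(i) and (iii), $|\wh w|^2$ is admissible as well.

\medskip\noindent\textbf{Part (ii).}
Write $\lambda=\lambda_\theta(\mu)$ and $e=e_\theta(\mu)$. Since $Y=S_0w+t_0w$,
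\[
m_0(\mu)-m_\theta(\mu)=\int f_0\,\wh e\,\overline{\wh w}-t_0\lambda^\top w.
\]
The normal equations under $\theta$ give $t\lambda^\top w=\int f_\theta\,\wh e\,\overline{\wh w}$. Therefore
\[
m_0(\mu)-m_\theta(\mu)=\int\{f_0-(t_0/t)f_\theta\}\,\wh e\,\overline{\wh w}.
\]
Apply Cauchy--Schwarz with weight $f_\theta$. One factor is $(\int f_\theta|\wh e|^2)^{1/2}\le s_\theta(\mu)$. By \eqref{eq:admissible}, the other is at most $C(B+|\Delta t|\sqrt M)=CB_+$.

\medskip\noindent\textbf{Part (iii).}
Concavity of $\log\det$ gives
\[
\tr\{\Sigma_\theta^{-1}(\Sigma_\theta-\Sigma_0)\}\le\log\det\Sigma_\theta-\log\det\Sigma_0\le\tr\{\Sigma_0^{-1}(\Sigma_\theta-\Sigma_0)\}.
\]
For $\vartheta\in\{\theta,\theta_0\}$, the corresponding trace equals $\Delta t\,\tr\Sigma_\vartheta^{-1}+\int(f_\theta-f_0)q_\vartheta$. Here $\tr\Sigma_\vartheta^{-1}\ge n^2/\tr\Sigma_\vartheta\ge cn$, and the integral is at most $CB\sqrt M$ in absolute value. Use the left inequality if $\Delta t>0$ and the right inequality otherwise.

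\medskip\noindent\textbf{Part (iv).}
Since $R_n^{|\Delta\nu|}\le C$, Lemma~\ref{lem:design}(iii) gives, for $\vartheta\in\{\theta,\theta_0\}$,
\begin{equation}\label{eq:operator}
s_\vartheta^2\Bigl(\sum_kv_k\psi_k\Bigr)\le CR_n^{-2\beta_0}|v|^2.
\end{equation}
The bound on the means follows from part (ii) by taking the supremum over unit vectors $v$.

For the variances, put $e_k=e_\vartheta(\psi_k)$ and $q=R_n^{2\beta_0}\sum_k|\wh e_k|^2$. Then $q\le Cn^3$ and $\int f_\vartheta q\le CN\le CM$. For a complex unit vector $v$, apply \eqref{eq:operator} to its real and imaginary parts. This gives $\int f_\vartheta|\sum_kv_k\wh e_k|^2\le CR_n^{-2\beta_0}$. Apply Lemma~\ref{lem:design}(i) to $\sum_kv_ke_k$, and take the supremum over $v$ at each frequency. We obtain $f_\vartheta q\le C$, so $q$ is admissible.

Now take $\vartheta=\theta_0$ and insert its weights in the primal formula for $\theta$:
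\begin{align*}
\sum_k\{s_\theta^2(\psi_k)-s_0^2(\psi_k)\}
&\le R_n^{-2\beta_0}\int|f_\theta-f_0|q+|\Delta t|\sum_k|\lambda_0(\psi_k)|^2\\
&\le CR_n^{-2\beta_0}(B\sqrt M+|\Delta t|N)\le CR_n^{-2\beta_0}B_+\sqrt M.
\end{align*}
Here we used $t_0|\lambda_0(\psi_k)|^2\le s_0^2(\psi_k)$. Taking $\vartheta=\theta$ bounds the opposite difference in the same way. \qed

\subsection{Proof of Lemma~\ref{lem:rounds}}

We have $c/\sqrt{n+1}\le\varsigma_j\le C$ for $j<n$. The rounds in the sum therefore fall into at most $CL$ groups of the form $r\le\varsigma_j<2r$, with $r$ dyadic. Fix one group. Its sites lie in $\{G\le2br\}$.

Choose a constant $C'\ge2$ so that $C'r\ge1/(n+1)$ for every group. Let $h$ be the smallest dyadic number with $h^{\nu_0}\ge C'br\sqrt L$. If $h\le1$, Lemma~\ref{lem:good}(v) places the sites of the group in at most $CL$ cells of side $h$. If $h>1$, the same is true because $D$ is bounded.

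Let $h'$ be the largest dyadic number with $(h')^{\nu_0}\le c'r$, for a small constant $c'$. Then $h'\le\min\{1,h\}$. After subdivision, the sites lie in at most $CL(b\sqrt L)^{d/\nu_0}$ cells of side $h'$. For the set $J$ of rounds of the group in one such cell, Lemma~\ref{lem:design}(iv) gives
\[
\sum_{j\in J}\varsigma_j^2\le CL+C|J|(c'r)^2\le CL+\tfrac12\sum_{j\in J}\varsigma_j^2.
\]
Each cell thus contributes at most $CL$. Summing over the cells and the groups proves the lemma. \qed

\end{document}
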